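# The F. and M. Riesz and Makarov Theorems for Flat Boundaries of Higher Co-dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma\subset\mathbb R^n$ be a Reifenberg flat set of dimension $d\le n-2$, with a small constant. We assume neither that $\Gamma$ is Ahlfors regular nor that it has finite measure. We prove that its harmonic measure, in the sense of David, Feneuil, and Mayboroda, is absolutely continuous with respect to $\mathcal H^d$, with a scale-invariant bound. Hence it has dimension at least $d$, and it is equivalent to $\mathcal H^d|_\Gamma$ whenever the latter is locally finite. We also solve the qualitative free boundary problem in this class: a subset of finite measure is null for harmonic measure if and only if it is purely unrectifiable.

These results hold for the operator $-\operatorname{div}\operatorname{dist}(\cdot,\Gamma)^{d+1-n}\nabla$ when $d\le3$, for a regularized version of it for every $d$, and for the $p$-Laplacian with $p>n-d$. All of them are false for flat hypersurfaces of $\mathbb R^n$, $n\geq3$.

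## 1. Introduction

Two classical theorems describe the harmonic measure $\omega$ of a simply connected planar domain. F. and M. Riesz [RR] proved that $\omega$ is equivalent to arc length when the boundary has finite length. Makarov [Mak] proved that $\omega$ has dimension $1$, whatever the boundary.

In $\mathbb R^n$, $n\ge3$, Dahlberg [Da] established absolute continuity on Lipschitz graphs. In the other direction, $\omega$ is rectifiable on every set of finite $\mathcal H^{n-1}$ measure on which it is absolutely continuous [AHM]; see [To] for a recent survey. But the two planar theorems fail, even for boundaries that are as flat as one likes. Wolff's snowflakes [Wo, LVV] can have a harmonic measure of dimension smaller than $n-1$. Azzam, Mourgoglou, and Tolsa [AMT] built Reifenberg flat domains with locally finite surface measure in which $\omega$ charges a set of zero area. Only $\mathcal H^{n-1}\ll\omega$ survives [Ba].

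For an Ahlfors regular set $\Gamma$ of dimension $d<n-1$, David, Feneuil, and Mayboroda [DFM1] constructed a harmonic measure by means of operators whose coefficients have size $\operatorname{dist}(\cdot,\Gamma)^{d+1-n}$. With a suitable regularized distance, this measure is $A_\infty$ on small Lipschitz graphs [DFM2] and on all uniformly rectifiable sets [DM1, Fe]. The converse is more delicate. One of these operators has an absolutely continuous harmonic measure on every Ahlfors regular set [DEM], and the free boundary results of [DM2] are stated in terms of the Green function instead. The basic elliptic theory extends beyond Ahlfors regular sets [DFM3], and Lewis and Nyström [LN] developed a parallel theory for the $p$-Laplacian on Reifenberg flat sets. To our knowledge, however, all absolute continuity theorems in higher co-dimension assume Ahlfors regularity, and no analogue of the theorems of Riesz or Makarov is known.

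We prove such analogues for flat sets, that is, in the class where they fail in co-dimension one. Throughout, $1\le d\le n-2$, $\Gamma\subset\mathbb R^n$ is closed and nonempty, $\Omega=\mathbb R^n\setminus\Gamma$, and $\delta=\operatorname{dist}(\cdot,\Gamma)$. For $x\in\Gamma$ and $r>0$, set

$$\beta(x,r)=\inf_P\frac1r\max\Big\{\sup_{y\in\Gamma\cap B(x,r)}\operatorname{dist}(y,P),\ \sup_{y\in P\cap B(x,r)}\operatorname{dist}(y,\Gamma)\Big\},\tag{1.1}$$

where $P$ runs over the $d$-planes through $x$. We say that $\Gamma$ is *$\varepsilon$-flat* if $\beta(x,r)\le\varepsilon$ for all $x$ and $r$. Such a set may be a snowflake of dimension larger than $d$.

We consider the equation

$$\operatorname{div}\big(D^a|\nabla u|^{p-2}\nabla u\big)=0\tag{1.2}$$

in three cases.

* **(E)** $p=2$, $a=d+1-n$, $D=\delta$, and $d\le3$. This is the simplest operator of [DFM1].
* **(R)** $p=2$, $a=d+1-n$, $D=\Phi$, and $d$ is arbitrary. Here $\Phi$ is a smooth distance, defined in (3.6), which depends only on $\Gamma$ and satisfies $|\Phi/\delta-1|\le C\varepsilon$. The distances of [DFM2] are built from an Ahlfors regular measure, so they are not available here.
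* **(P)** $n-d<p<\infty$, $a=0$, and $d$ is arbitrary. The function $D$ plays no role, and we set $D=\Phi$.

In cases (E) and (R), $\omega$ is the harmonic measure with pole $X_0\in\Omega$, $u$ is the Green function with the same pole, and $U=\mathbb R^n\setminus\{X_0\}$. In case (P), $U$ is an open set, and $u\in C(U)$ vanishes on $\Gamma\cap U$ and is positive and $p$-harmonic in $U\setminus\Gamma$. Then $\omega$ is the measure $\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ on $\Gamma\cap U$.

A ball $B$ is *allowed* if it is centered on $\Gamma$ and $100B\subset U$. We write $\mathcal H^d_\infty$ for the Hausdorff content.

**Theorem 1.1.** *For $1<q<\infty$ there exist $\varepsilon>0$ and $C$, depending only on $n,d,p,q$, with the following property. Let $\Gamma$ be $\varepsilon$-flat and let $B$ be an allowed ball of radius $r$. If $B_i$ are disjoint balls centered on $\Gamma\cap B$, with radii $r_i\le r$, then*

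$$\sum_i\Big(\frac{\omega(B_i)}{r_i^d}\Big)^qr_i^d\le C\Big(\frac{\omega(B)}{r^d}\Big)^qr^d.\tag{1.3}$$

*Consequently, for every Borel set $E\subset\Gamma\cap B$,*

$$\frac{\omega(E)}{\omega(B)}\le C\Big(\frac{\mathcal H^d_\infty(E)}{r^d}\Big)^{1-1/q}.\tag{1.4}$$

*In particular $\omega\ll\mathcal H^d$, and $\omega$ vanishes on every set of dimension smaller than $d$.*

The last assertion is the analogue of Makarov's lower bound. The next theorem is the analogue of the F. and M. Riesz theorem.

**Theorem 1.2.** *Let $1<q<\infty$, and let $\Gamma$ be $\varepsilon$-flat with $\varepsilon=\varepsilon(n,d,p,q)$ small. If $\mathcal H^d|_\Gamma$ is locally finite, then $\omega$ and $\mathcal H^d$ are mutually absolutely continuous on $\Gamma\cap U$. The density $k=d\omega/d\mathcal H^d$ satisfies*

$$\Big(r^{-d}\int_{\Gamma\cap B}k^q\,d\mathcal H^d\Big)^{1/q}\le C\,\frac{\omega(B)}{r^d}\tag{1.5}$$

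*for every allowed ball $B$ of radius $r$, with $C$ independent of $\mathcal H^d(\Gamma\cap B)$.*

The third theorem contains the converse direction: harmonic measure detects rectifiability.

**Theorem 1.3.** *Let $\Gamma$ be $\varepsilon$-flat with $\varepsilon=\varepsilon(n,d,p)$ small. Let $E\subset\Gamma\cap U$ be a Borel set of $\sigma$-finite $\mathcal H^d$ measure. Then $\omega(E)=0$ if and only if $E$ is purely $d$-unrectifiable.*

Finally, on snowflakes the dimension goes up, even for curves.

**Theorem 1.4.** *Let $\Gamma$ be as in Theorem 1.3. Suppose that $\beta(x,r)\geq\beta_0>0$ for all $x\in\Gamma$ and $0<r\le r_0$. Then $\omega\ll\mathcal H^{d'}$ for some $d'=d'(n,d,p,\beta_0)>d$.*

Let us explain why the co-dimension helps. Bending a plane with a small slope $\theta$ increases its area by about $\theta^2$, which lowers the average density of $\omega$. In co-dimension one it also makes the density oscillate by about $\theta$. The variance of this oscillation competes with the gain in area, and Wolff showed that either can win. In higher co-dimension the normal spheres are connected, and the first order effect has mean zero on them. The variance is then much smaller than $\theta^2$, so the gain in area always wins.

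To make this precise at all scales at once, we span $\Gamma$ by a minimal surface $\Sigma$ in hyperbolic space, on which the gain in area is an exact identity (Section 3). We identify $\Omega$ with the unit normal bundle of $\Sigma$ and estimate the error terms (Sections 4 and 5). We then use the equation twice, first as it stands and then averaged over the normal spheres (Section 6).

Several ingredients come from earlier work. Minimal surfaces with a prescribed boundary at infinity go back to Anderson [An]. Bishop [Bi] relates their curvature to $\beta$-numbers, and Hershkovits [He] smooths Reifenberg sets by mean curvature flow. The normal coordinates are those of Epstein [Ep]. Integration by parts with the quotient of the Green function by a smooth distance is used in [Fe].

Two limitations should be noted. Flatness is essential to our argument, and we do not know whether the F. and M. Riesz theorem holds for every rectifiable curve in $\mathbb R^3$. We also do not treat the Euclidean distance when $d\ge4$; the condition $d\le 3$ is used only in (5.5).

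## 2. Flat Sets and the Elliptic Theory

In the sequel $\Gamma$ is $\varepsilon$-flat and $\varepsilon$ is small. Constants depend only on $n,d,p$, and on $q$ when it is present, unless a subscript says otherwise.

Let $P(x,r)$ be a plane that realizes the infimum in (1.1). Planes associated to comparable radii and nearby centers are $C\varepsilon$-close. Let $A_r(x)$ be a point of $B(x,r)$ such that $\delta(A_r(x))\geq r/2$. Since $n-d\ge2$, flatness gives the Harnack chain condition in $\Omega$. Set

$$\xi=\frac{p-n+d-a}{p-1}>0,\qquad \Theta(x,r)=\frac{\omega(B(x,r))}{r^d}.$$

When $\Gamma$ is a plane, $D=\delta$ and $\delta^\xi$ solves (1.2). The next lemma contains everything that we need from the elliptic theory. In case (R) it uses $\Phi\approx\delta$, which is proved independently in Section 3.

**Lemma 2.1.** *There is $\alpha>0$ such that, for $x\in\Gamma$ and $B(x,4r)\subset U$,*

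$$\sup_{B(x,s)}u\le C(s/r)^\alpha u(A_r(x))\quad\text{for }0<s\le r,\tag{2.1}$$

$$\omega(B(x,r))\approx r^{a+n-p}u(A_r(x))^{p-1}.\tag{2.2}$$

*In particular, $\omega(B(x,2r))\le C\omega(B(x,r))$ if $B(x,8r)\subset U$. Moreover, if $\Gamma$ is a plane, every positive solution of (1.2) in $\Omega$ that vanishes continuously on $\Gamma$ is a multiple of $\delta^\xi$.*

*Proof.* In case (P), (2.1) and (2.2) are the boundary Hölder, Carleson, and measure estimates of [LN]. That paper also proves that, for two positive solutions vanishing on $\Gamma\cap B(x,4r)$, the function $\log(u/v)$ oscillates by at most $C(s/r)^\alpha$ on $B(x,s)$ when $s\le r/C$. Letting $r\to\infty$ gives the last assertion.

In the linear cases we check the hypotheses of [DFM3]. Fix a large $K$ and take $\varepsilon\le K^{-2}$. Each set $\Gamma\cap B(x,r)$ is covered by $CK^d$ balls of radius $r/K$, and contains $K^d/C$ points at mutual distances at least $r/K$. By iteration, the upper and lower Assouad dimensions of $\Gamma$ lie in $[d-\frac14,d+\frac14]$, with uniform constants.

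The upper bound implies that $dm=\delta^{d+1-n}dX$ is doubling and that $m(B(x,r))\approx r^{d+1}$ for $x\in\Gamma$. By the lower bound and [BG, KL], $\Gamma$ carries a doubling measure $\mu$ such that $\mu(B(x,r))\geq C^{-1}(r/s)^{d-1/2}\mu(B(x,s))$ for $s<r$. The constants depend only on the covering constants. Therefore $m(B(x,r))/(r\mu(B(x,r)))$ increases at most by a factor $C(r/s)^{1/2}$ between the radii $s$ and $r$.

We also have corkscrew points and Harnack chains, and the weight is essentially constant on Whitney balls. These are the hypotheses of [DFM3]. That paper gives the existence of $\omega$ and $u$, the estimate (2.1), and $\omega(B(x,r))\approx r^{-2}m(B(x,r))u(A_r(x))$, which is (2.2).

If $\Gamma$ is a plane, the comparison principle of [DFM1, Chapter 11], applied in larger and larger balls, shows that every positive solution $v$ vanishing on $\Gamma$ is comparable to $\delta$. Apply this to $v-c\delta$, where $c=\inf v/\delta$. We get $v=c\delta$. $\square$

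## 3. The Minimal Filling

Let $\mathbb H=\mathbb R^n\times(0,\infty)$, with points $z=(y,t)$ and metric $t^{-2}(|dy|^2+dt^2)$. Gradients, tensors, and volumes on submanifolds of $\mathbb H$ refer to this metric. The norms $|y|$ and $|z|$ of points are Euclidean.

**Lemma 3.1.** *There is a closed, smooth, minimal submanifold $\Sigma\subset\mathbb H$ of dimension $d+1$ such that*

$$\delta(y)\le C\varepsilon t\quad\text{for }(y,t)\in\Sigma,\tag{3.1}$$

*and with the following property. For $x\in\Gamma$ and $r>0$, $\Sigma$ coincides in the box $\{|y-x|<10r,\ r/10<t<10r\}$ with the graph of a function $f$ over $P(x,r)\times(0,\infty)$, and the Euclidean derivatives of $f$ satisfy*

$$r^{j-1}|\nabla^jf|\le C\varepsilon\quad\text{for }0\le j\le4.\tag{3.2}$$

*Proof.* We first construct an approximate surface. For each dyadic radius, choose a maximal net in $\Gamma$ at that scale, and call $(x_i,r_i)$ the resulting centers and radii. Take smooth functions $\psi_i\geq0$, supported in $\{|y-x_i|<4r_i,\ r_i/2<t<2r_i\}$, with scale-invariant bounds on all derivatives and with $\sum\psi_i=1$ on $O=\{\delta(y)<t\}$.

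Let $N_i$ be the orthogonal projection onto the normal space of $P(x_i,r_i)$. Let $N(z)$ be the spectral projection of $\sum\psi_i(z)N_i$ associated to the eigenvalues close to $1$. Set

$$v(z)=\sum_i\psi_i(z)N_i(y-x_i),\qquad\Sigma_0=\{z\in O:\ N(z)v(z)=0\}.$$

In a box as in the statement, let $N_P$ be the normal projection associated to $P(x,r)$. Then $N-N_P$ and $r^{-1}(v-N_P(y-x))$ are $O(\varepsilon)$, together with their scaled derivatives. The equation $Nv=0$ is equivalent to $N_PNv=0$. By the implicit function theorem, $\Sigma_0$ satisfies (3.1), and (3.2) for every $j$.

Vertical half-planes are totally geodesic. So $\Sigma_0$ has bounded geometry, and its second fundamental form is $O(\varepsilon)$ with all derivatives. For a small normal field $\eta$ on $\Sigma_0$, the minimal surface equation for the graph $\exp\eta$ reads

$$(\Delta^\perp-(d+1))\eta=-H_0+Q(\eta).$$

Here $H_0=O(\varepsilon)$ is the mean curvature of $\Sigma_0$, and $Q(0)=0$. On a ball of radius $C\varepsilon$, the map $Q:C^{4,1/2}\to C^{2,1/2}$ has Lipschitz constant $O(\varepsilon)$.

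The operator on the left is invertible between these spaces, with a uniform bound. Indeed, Kato's inequality and the maximum principle give an $L^\infty$ bound for the Dirichlet problems on an exhaustion of $\Sigma_0$, and the Schauder estimates do the rest. The $L^\infty$ bound holds for all bounded solutions by the Omori–Yau maximum principle, which gives uniqueness. The contraction principle yields a solution $\eta$ of norm $O(\varepsilon)$, and we let $\Sigma$ be its graph. $\square$

Two surfaces with these properties are small normal graphs over each other, so the uniqueness of the fixed point shows that they coincide. Thus $\Sigma$ depends only on $\Gamma$.

If $\varepsilon$ is small in terms of $K$, the graph description holds with $K$ in place of $10$ and $C_K$ in place of $C$. In particular, $\Gamma_t=\{y:(y,t)\in\Sigma\}$ is a smooth $d$-manifold, at Hausdorff distance at most $C\varepsilon t$ from $\Gamma$.

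Let $e=t\,\partial_t$ be the unit vertical field. Along $\Sigma$, write

$$e=T+\zeta,\qquad\vartheta=|\zeta|,$$

where $T=\nabla\log t$ is tangent and $\zeta$ is normal. We call $\vartheta$ the *tilt*. Let $S$ be the second fundamental form of $\Sigma$, and let $S_\nu$ be the shape operator in the direction $\nu$. By (3.2), $\vartheta+|\nabla\zeta|+|S|\le C\varepsilon$. Finally, set

$$d\lambda=t^d\,d\mathrm{vol}_\Sigma.$$

This measure is $dy\,dt/t$ when $\Gamma$ is a plane.

**Lemma 3.2.** *For every tangent vector $v$,*

$$\nabla_vT=-v+\langle v,T\rangle T+S_\zeta v,\qquad\nabla_v\zeta=\langle v,T\rangle\zeta-S(v,T).\tag{3.3}$$

*Moreover,*

$$\operatorname{div}(t^dT)=-(d+1)\,\vartheta^2\,t^d,\tag{3.4}$$

$$\vartheta(z)^2+|\nabla\zeta(z)|^2\le C\int_{B_\Sigma(z,1)}\vartheta^2\,d\mathrm{vol}.\tag{3.5}$$

*Proof.* In $\mathbb H$, the covariant derivative of $e$ in the direction $v$ is $-v+\langle v,e\rangle e$. Taking tangential and normal parts gives (3.3). Since $\operatorname{tr}S=0$, we get $\operatorname{div}T=-d-\vartheta^2$. Together with $\nabla t^d=d\,t^dT$ and $|T|^2=1-\vartheta^2$, this gives (3.4).

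The Codazzi equations and minimality give $\operatorname{div}S=0$. So, in an orthonormal frame $(e_i)$,

$$\Delta^\perp\zeta=(\operatorname{div}T)\zeta+\nabla_T\zeta-S(T,T)-\sum_iS(e_i,S_\zeta e_i).$$

By (3.3), $S(T,T)=|T|^2\zeta-\nabla_T\zeta$. Hence $|\Delta^\perp\zeta|\le C(|\zeta|+|\nabla\zeta|)$, and (3.5) follows from interior elliptic estimates. $\square$

The identity (3.4) expresses the gain in area mentioned in the introduction.

We call *flow lines* the integral curves of $T/|T|^2$. Parametrized by height, they have the form $(y_s,s)$, with $|\dot y_s|\le2\vartheta(y_s,s)$. Each flow line tends to a point of $\Gamma$ as $s\to0$. By the Arzelà–Ascoli theorem, every point of $\Gamma$ is such a limit.

Let $M$ be the unit normal bundle of $\Sigma$. A tangent vector to $M$ has a horizontal part $v\in T\Sigma$ and a vertical part $\dot\nu$, and we give $M$ the metric $|v|^2+|\dot\nu|^2$. Functions on $\Sigma$ are viewed as functions on $M$, and $T$ is lifted horizontally. A bar denotes the average over the fibers, which are spheres of dimension $n-d-1\geq1$. We denote by $d\nu$ the normalized measure on the fibers.

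We identify $\nu$ with a Euclidean unit vector $(\nu',\nu_0)\in\mathbb R^n\times\mathbb R$. Then $\nu_0=\langle\nu,\zeta\rangle$. The geodesic that starts from $z=(y,t)$ in the direction $\nu$ ends at

$$\Psi(z,\nu)=y+\frac{t\,\nu'}{1-\nu_0}.$$

Our regularized distance is

$$\Phi(X)=\min_{(y,t)\in\Sigma}\frac{|X-y|^2+t^2}{2t}\qquad\text{for }X\in\Omega.\tag{3.6}$$

**Lemma 3.3.** *The map $\Psi$ is a diffeomorphism from $M$ onto $\Omega$. We have $\delta\circ\Psi=(1+O(\varepsilon))t$ and*

$$\Phi\circ\Psi=\frac t{1-\nu_0},\qquad\Psi^*|dX|^2=\Phi^2\big(|(I-S_\nu)v|^2+|\dot\nu|^2\big).\tag{3.7}$$

*Proof.* By (3.2), $\Psi$ is $O(\varepsilon)$-close in $C^1$, in each box and after scaling, to the polar coordinates around a plane. This gives the estimate for $\delta\circ\Psi$. It also shows that two preimages of the same point are $O(\varepsilon)$-close in $M$, and hence equal.

For $X\in\Omega$, the function minimized in (3.6) is proper on $\Sigma$, by (3.1). Its logarithm is a Busemann function for $X$. So at a minimum point the geodesic towards $X$ is normal to $\Sigma$, and $\Psi$ is onto. Substituting $X=\Psi(z,\nu)$ gives the first formula in (3.7).

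In the hyperboloid model, the null vector $z+\nu$ equals $\Phi(X)^{-1}\iota(X)$, where $\iota$ is the standard isometric embedding of $\mathbb R^n$ in the light cone. Its differential is $(I-S_\nu)v+\dot\nu$. Taking Lorentz norms gives the second formula. $\square$

In particular $\Phi$ is smooth, $|\nabla\Phi|\le C$, and $|\Phi/\delta-1|\le C\varepsilon$.

## 4. Weighted Estimates on the Filling

Our aim in this section is to control the geometry of $\Sigma$ by the tilt, in weighted $L^2$ norms. Assume that $0\in\Gamma$, and set $\Sigma^*=\Sigma\cap\{|z|\le100\}$.

The field $T/|T|^2$ has divergence $O(\varepsilon)$ with respect to $\lambda$. Following flow lines upwards, we obtain

$$\lambda\big(\Sigma^*\cap\{s<t<2s\}\big)\le Cs^{-C\varepsilon}.\tag{4.1}$$

Let $\kappa_0\in(0,1/32)$ be a small dimensional constant, to be fixed in Lemma 4.2. A locally Lipschitz function $\rho>0$ on $\Sigma^*$ is an *admissible weight* if

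$$|\nabla\log\rho|\le\kappa_0,\qquad\rho\le t^{-1/16},\qquad\int_{\Sigma^*}\rho\,d\lambda<\infty.$$

No constant will depend on the value of the last integral. By (4.1),

$$\int_{\Sigma^*}t^{1/8}\rho\,d\lambda\le C.\tag{4.2}$$

Let $\phi(z)=\min\{1,(2-|z|)_+\}$. Then $|\nabla\phi|\le t$, so every term that contains $\rho|\nabla\phi|$ and bounded factors contributes $O(1)$, by (4.2). For a function or tensor $F$ on $\Sigma$ or on $M$, set

$$\|F\|^2=\int_\Sigma\overline{|F|^2}\,\rho\,\phi\,d\lambda.$$

We shall integrate by parts against $\rho\phi$, which does not vanish near $t=0$. This is justified by inserting a cutoff at height $s$. The additional term is at most $C\int_{\Sigma^*\cap\{s<t<2s\}}\rho\,d\lambda$, which tends to $0$.

For $z=(y,t)\in\Sigma$, let $\Pi_z$ be the orthogonal projection onto the direction of the tangent plane to $\Gamma_t$ at $y$. For $j\geq0$, set

$$W_j(z)=\{(y',s)\in\Sigma:\ |y'-y|\le5t,\ 2^{-j-1}t\le s\le2^{-j}t\},$$

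$$W_j'(z)=\{(y',s)\in W_j(z):\ |\Pi_z(y'-y)|\le2^{-j/2}t\}.$$

Let $F_j(z)$ and $F'_j(z)$ be the suprema of $\vartheta+|\nabla\zeta|$ on $W_j(z)$ and $W_j'(z)$, with $\sup\emptyset=0$.

**Lemma 4.1.** *For every admissible weight,*

$$\|F_j\|^2\le C2^{j(d+3/16)}(\|\vartheta\|^2+1),\qquad\|F_j'\|^2\le C2^{j(d/2+3/16)}(\|\vartheta\|^2+1).$$

*Proof.* By (3.5), $F_j(z)^2$ is at most $C\int\vartheta^2d\mathrm{vol}$ over the $1$-neighborhood of $W_j(z)$ in $\Sigma$. The same holds for $F_j'$ and $W_j'$.

Let $z\in\operatorname{supp}\phi$, and let $z'=(y',s)$ lie in one of these neighborhoods. We can join $z'$ to $z$ in $\Sigma^*$ by following a flow line to height $t$ and then moving along $\Gamma_t$. This path has length at most $C+2j\log2$, so $\rho(z)\le C2^{j/16}\rho(z')$. Also $\phi(z)\le\phi(z')+C(2^js)^{1/8}$. Hence

$$\rho(z)\phi(z)\le C2^{3j/16}\rho(z')\big(\phi(z')+s^{1/8}\big).\tag{4.3}$$

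Now fix $z'$. In the case of $F_j$, the corresponding points $z$ satisfy $t\approx2^js$ and $|y-y'|\le Ct$. They form a set of $\lambda$-measure at most $C2^{jd}s^d$.

In the case of $F_j'$, they also satisfy $|\Pi_z(y'-y)|\le C2^{-j/2}t$. If $z_1,z_2$ are two such points with the same height $t$, then $\|\Pi_{z_1}-\Pi_{z_2}\|\le C\varepsilon|y_1-y_2|/t$. Thus

$$|\Pi_{z_1}(y'-y_1)-\Pi_{z_2}(y'-y_2)|\geq\tfrac12|y_1-y_2|.$$

So at each height these points form a set of diameter at most $C2^{-j/2}t$, and their total $\lambda$-measure is at most $C2^{jd/2}s^d$.

The lemma follows from Fubini's theorem, (4.3), and (4.2). $\square$

**Lemma 4.2.** *If $\kappa_0$ is small enough, then $\|S\|^2\le C(\|\vartheta\|^2+1)$ for every admissible weight.*

*Proof.* Consider the symmetric tensor

$$\mathcal T(v,w)=|S|^2\langle v,w\rangle-2\sum_i\langle S(v,e_i),S(w,e_i)\rangle.$$

It is divergence free, by the Codazzi equations and $\operatorname{div}S=0$. Its trace is $(d-1)|S|^2$. By (3.3), $\nabla(t^dT)=t^d\big((d+1)T\otimes T-I+S_\zeta\big)$. Therefore

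$$\langle\mathcal T,\nabla(t^dT)\rangle=t^d\Big(2|S|^2-2(d+1)|S(T,\cdot)|^2+O(\varepsilon)|S|^2\Big).$$

Testing $\operatorname{div}\mathcal T=0$ with the field $\rho\phi\,t^dT$ gives

$$2\|S\|^2\le2(d+1)\|S(T,\cdot)\|^2+C(\varepsilon+\kappa_0)\|S\|^2+C.$$

We absorb the middle term on the right. By (3.3), $|S(T,\cdot)|\le F_0$, and Lemma 4.1 concludes. $\square$

## 5. The Distance to the Boundary

The coefficient of (1.2) enters through the function

$$\gamma=\frac{D\circ\Psi}t-1$$

on $M$, which satisfies $|\gamma|\le C\varepsilon$. We show that $\gamma$ is controlled by the tilt, and that its average over the fibers is much smaller.

**Lemma 5.1.** *Let $\theta>0$. If $\varepsilon$ is small enough in terms of $\theta$, then for every admissible weight*

$$\|\gamma\|\le C(\|\vartheta\|+1),\qquad\|\bar\gamma\|\le\theta\,(\|\vartheta\|+1),\tag{5.1}$$

*where $C$ does not depend on $\theta$.*

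*Proof.* If $D=\Phi$, then $\gamma=\nu_0/(1-\nu_0)$ by (3.7). So $|\gamma|\le2\vartheta$ and $|\bar\gamma|\le C\vartheta^2$, which gives (5.1). We turn to case (E).

Fix an integer $N\geq1$, and set

$$\tau=2^{-N},\qquad b=\sum_{j\le N}F_j,\qquad R=\sum_{j\geq N}2^{-j}F_j'.$$

Assume that $\varepsilon$ is small in terms of $N$. We first prove a pointwise estimate at $(z,\nu)\in M$, and for this we translate and dilate so that $z=(0,1)$.

Let $P$ be the tangent plane to $\Gamma_1$ at $0$, and let $\Pi=\Pi_z$. For $|y|\le10$ and $\tau\le s\le1$, $\Sigma$ is the graph of a function $f(x,s)\in P^\perp$, where $x\in P$. This function has norm at most $C_N\varepsilon$ in $C^3$, and $f(0,1)=0$, $\nabla_xf(0,1)=0$.

The vector $\partial_s+\partial_sf$ is tangent to $\Sigma$. So $\zeta$, normalized as a Euclidean vector, is minus the normal projection of $\partial_sf$. It follows that $|\partial_sf|+|\nabla\partial_sf|\le C_N(\vartheta+|\nabla\zeta|)$. Set $f_0=f(0,\tau)$ and $L=|\nabla_xf(0,\tau)|$. Integrating in $s$, we get

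$$|f_0|+L\le C_N\min\{b,\varepsilon\}.\tag{5.2}$$

Next consider a flow line $(y_s,s)$, $0<s\le\tau$, such that $y_\tau=x+f(x,\tau)$ with $|x|\le4$. We claim that

$$\int_0^\tau|\dot y_s|\,ds\le2R+C\varepsilon|x|^2.\tag{5.3}$$

Let $s_0$ be the supremum of the $s\le\tau$ for which $|\Pi y_s|>\sqrt s$, with $s_0=0$ if there is none. For $s_0<s<\tau$, the point $(y_s,s)$ lies in the set $W_j'(z)$ that corresponds to its height. So the length $\ell_1$ of this part of the curve $s\mapsto y_s$ is at most $R$, and also at most $C\varepsilon$. Since $\sqrt{s_0}\le|x|+\ell_1$, the remaining part has length at most $C\varepsilon s_0\le C\varepsilon(|x|^2+\ell_1)$. This proves (5.3).

Let $X=\Psi(z,\nu)$. Since $\nu$ is normal to $P$, we have $X\in P^\perp$. Applying (5.3) with $x=0$ gives

$$\delta(X)\le|X-f_0|+2R.$$

For the opposite bound, take a flow line that tends to a point of $\Gamma$ nearest to $X$. It satisfies $|x|\le4$, and

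$$|X-y_\tau|\geq|X-f(x,\tau)|+\frac{|x|^2}{10}\geq|X-f_0|+\frac{|x|^2}{10}-L|x|-C_N\varepsilon|x|^2.$$

Together with (5.3), this yields $\delta(X)\geq|X-f_0|-CL^2-2R$.

Finally, $X=\nu'/(1-\nu_0)$ and $|\nu_0|\le\vartheta$, so

$$|X-f_0|=1+\nu_0-\langle\nu',f_0\rangle+O(\vartheta^2+|f_0|^2).$$

Using (5.2), we conclude that

$$\big|\gamma-\nu_0+\langle\nu',f_0\rangle\big|\le C_N\,\varepsilon\,b+2R.\tag{5.4}$$

The function $\nu_0-\langle\nu',f_0\rangle$ is linear in $\nu$, so its average vanishes. Hence

$$|\gamma|\le C_Nb+2R,\qquad|\bar\gamma|\le C_N\varepsilon b+2R.$$

By Lemma 4.1, $\|b\|\le C_N(\|\vartheta\|+1)$. Since $d\le3$, the same lemma gives

$$\|R\|\le C\sum_{j\geq N}2^{-j}2^{j(d/4+3/32)}(\|\vartheta\|+1)\le C2^{-N/8}(\|\vartheta\|+1).\tag{5.5}$$

The first estimate in (5.1) follows by taking $N=1$. For the second, choose $N$ large and then $\varepsilon$ small. $\square$

## 6. The Main Estimate

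Define a positive function $h$ on $\Psi^{-1}(U\setminus\Gamma)$ by

$$u\circ\Psi=t^\xi\,h^{1/(p-1)},$$

and set $g=\nabla\log h$. Notice that $a+n-p+\xi(p-1)=d$. By (2.2) and Harnack's inequality,

$$h(z,\nu)\approx\bar h(z)\approx\Theta(x,t)\tag{6.1}$$

when $z=(y,t)\in\Sigma$, $x\in\Gamma$, $|x-y|\le10t$, and $B(x,100t)\subset U$. So $h$ is the density of $\omega$ at scale $t$. We begin by showing that it varies slowly.

**Lemma 6.1.** *For each $\eta>0$ there is $K$ such that, if $\varepsilon$ is small enough in terms of $\eta$, then $|g|\le\eta$ on the fiber over every $(y,t)\in\Sigma$ such that $B(y,Kt)\subset U$.*

*Proof.* Otherwise there are counterexamples with $\varepsilon_k\to0$ and $K_k\to\infty$, which we may place at $(y,t)=(0,1)$. Along a subsequence, the sets $\Gamma_k$ converge locally to a plane $P$, and the fillings converge in $C^3_{loc}$ to $P\times(0,\infty)$.

Normalize $u_k$ to be $1$ at a fixed point outside $P$. By Harnack's inequality and (2.1), a subsequence converges locally uniformly on $\mathbb R^n$. The limit vanishes on $P$ and is positive elsewhere.

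Away from $P$, the coefficients $D_k^a$ are locally uniformly Lipschitz and converge to $\operatorname{dist}(\cdot,P)^a$. So the interior $C^{1,\alpha}$ estimates give convergence in $C^1_{loc}(\mathbb R^n\setminus P)$, and the limit is a solution. By Lemma 2.1, it is a multiple of $\operatorname{dist}(\cdot,P)^\xi$. Thus $h_k$ tends to a positive constant in $C^1_{loc}$, a contradiction. $\square$

Set $\kappa=\kappa_0/4$. Let $\ell$ be a $\frac12$-Lipschitz function on $\mathbb R^n$ with a positive infimum. It will play the role of a stopping time. Define

$$\chi(y,t)=\min\{1,t/\ell(y)\}^\kappa,\qquad\Lambda=\mathbf 1_{\{t<\ell(y)\}}.$$

Almost everywhere on $\Sigma$, $\nabla\log\chi=\kappa\Lambda(T-\nabla\log\ell)$, and $|\nabla\log\ell|\le\frac12$ where $\Lambda=1$. Hence

$$\langle T,\nabla\log\chi\rangle\geq\frac\kappa4\Lambda,\qquad|\nabla\log\chi|\le2\kappa\Lambda.\tag{6.2}$$

**Proposition 6.2.** *For $q>1$ there exist $\varepsilon$, $K$, and $C$, independent of $\ell$, such that if $0\in\Gamma$ and $B(0,K)\subset U$, then*

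$$\int_{\Sigma\cap\{|z|\le1\}}(\vartheta^2+\Lambda)\,\bar h^q\,\chi\,d\lambda\le C\,\omega(B(0,1))^q.\tag{6.3}$$

*Proof.* Let $\eta$ be small, with $q\eta\le\kappa/4$; it will be chosen at the end. Take $\varepsilon\le\eta$ small and $K$ large, so that $|g|\le\eta$ over $\Sigma\cap\{|z|\le200\}$. Then $|\nabla\log\bar h|\le\eta$ there. Since the fibers are connected, we also have

$$|h/\bar h-1|\le C\eta.\tag{6.4}$$

This estimate is what fails in co-dimension one.

Integrating along flow lines and using (6.1), we get $\bar h\le C\omega(B(0,1))\,t^{-2\eta}$ on $\Sigma^*$. Multiply $u$ by a constant, and $\omega$ accordingly, so that $\omega(B(0,1))\approx1$ and $\bar h^q\le t^{-1/16}$ on $\Sigma^*$. Then

$$\rho=\bar h^q\chi$$

is an admissible weight. Indeed, $|\nabla\log\rho|\le q\eta+2\kappa\le\kappa_0$. Moreover $\rho\le C_\ell\,t^{\kappa/2}$, so $\rho$ is integrable by (4.1). We use the norms associated to this weight. All the norms below are finite.

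**Step 1: the equation on $M$.** Let $J$ be the operator equal to $(I-S_\nu)^{-2}$ on horizontal vectors and to the identity on vertical ones. By (3.7), and since $\nabla(u\circ\Psi)=\xi\,(u\circ\Psi)\big(T+\frac g{\xi(p-1)}\big)$, the equation (1.2) becomes

$$\int_Mh\,\langle Z,\nabla\varphi\rangle\,d\lambda\,d\nu=0\tag{6.5}$$

for compactly supported Lipschitz functions $\varphi$ over $\Sigma^*$. Here $Z=\mathcal F\big(T+\frac g{\xi(p-1)}\big)$, with

$$\mathcal F(V)=(1+\gamma)^a(1-\nu_0)^{p-n}\det(I-S_\nu)\,\langle JV,V\rangle^{\frac{p-2}2}JV.$$

Set

$$\mathcal M=\frac{I+(p-2)T\otimes T}{\xi(p-1)}.$$

This operator is uniformly positive definite and preserves horizontal and vertical vectors. Its horizontal part depends only on $z$. Since $D\mathcal F=I+(p-2)T\otimes T+O(\eta)$ at distance $O(\eta)$ from $T$, we have

$$Z=\mathcal F(T)+\mathcal Mg+O(\eta|g|).\tag{6.6}$$

The vector $\mathcal F(T)$ is horizontal. Because $|T|^2=1-\vartheta^2$, Taylor's formula shows that $\mathcal F(T)-T$ is the sum of two terms. The first is a linear function of $(\gamma,\nu_0,S_\nu)$, with bounded coefficients that depend only on $z$. The second is $O(\gamma^2+\vartheta^2+|S|^2)$. The averages of $\nu_0$ and $S_\nu$ vanish, so

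$$|\mathcal F(T)-T|\le C(|\gamma|+\vartheta+|S|),\tag{6.7}$$

$$\big|\overline{\mathcal F(T)}-T\big|\le C|\bar\gamma|+C\varepsilon\big(\overline{|\gamma|}+\vartheta+|S|\big).\tag{6.8}$$

**Step 2: an energy inequality.** We state it so that it applies both on $M$ and on $\Sigma$. Let $H\approx\bar h$ satisfy $|\nabla\log H|\le\eta$, and set $G=\nabla\log H$. Suppose that the field

$$H\,(T+\mathcal MG+E)$$

is divergence free for the measure $d\lambda\,d\nu$, or $d\lambda$, and that $|E|\le C\eta$. We claim that, if $\eta$ is small enough,

$$\|\vartheta\|^2+\|G\|^2+\|\Lambda\|^2\le C(\|E\|^2+1).\tag{6.9}$$

Write $[F]$ for the integral of $F\,H^q\chi\,\phi$. Testing the equation with $H^{q-1}\chi\phi$ gives

$$\big[\langle T+\mathcal MG+E,\ (q-1)G+\nabla\log\chi\rangle\big]=O(1).$$

The identity (3.4) also holds on $M$, because parallel transport preserves $d\nu$. Testing it with $H^q\chi\phi$ gives

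$$\big[\langle T,\ qG+\nabla\log\chi\rangle\big]=(d+1)[\vartheta^2]+O(1).$$

We eliminate $[\langle T,G\rangle]$ between these two identities and obtain

$$
\begin{aligned}
&\frac{(q-1)(d+1)}q[\vartheta^2]+\frac1q\big[\langle T,\nabla\log\chi\rangle\big]+(q-1)\big[\langle\mathcal MG,G\rangle\big]\\
&\qquad=-(q-1)\big[\langle E,G\rangle\big]-\big[\langle\mathcal MG+E,\nabla\log\chi\rangle\big]+O(1).
\end{aligned}
$$

All three terms on the left are nonnegative. By (6.2), the second is at least $\kappa[\Lambda]/(4q)$, while the second term on the right is at most $C\eta\kappa[\Lambda]$ in absolute value. We absorb that term and apply the Cauchy–Schwarz inequality to $[\langle E,G\rangle]$. This proves (6.9).

**Step 3: a first use of the equation.** Apply (6.9) on $M$, with $H=h$. By (6.6) and (6.7),

$$|E|\le C(|\gamma|+\vartheta+|S|)+C\eta|g|.$$

Lemmas 4.2 and 5.1 give $\|g\|^2\le C(\|\vartheta\|^2+1)+C\eta^2\|g\|^2$. Hence

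$$\|g\|\le C(\|\vartheta\|+1).\tag{6.10}$$

**Step 4: the averaged equation.** Take $\varphi=\varphi(z)$ in (6.5). We find that $\overline{hZ^{\rm hor}}$ is divergence free on $\Sigma$ for the measure $\lambda$, where $Z^{\rm hor}$ is the horizontal part of $Z$. Horizontal derivatives commute with averaging, so $\overline{hg^{\rm hor}}=\nabla\bar h$. By (6.4) and (6.6)–(6.8),

$$\overline{hZ^{\rm hor}}=\bar h\,\big(T+\mathcal M\nabla\log\bar h+E'\big),$$

where

$$|E'|\le C|\bar\gamma|+C\eta\big(\overline{|\gamma|}+\vartheta+|S|+\overline{|g|}\big).$$

Now use Lemma 5.1 with $\theta=\eta$, Lemma 4.2, and (6.10). They give $\|E'\|\le C\eta(\|\vartheta\|+1)$. So (6.9), applied on $\Sigma$ with $H=\bar h$, yields

$$\|\vartheta\|^2+\|\Lambda\|^2\le C\eta^2\|\vartheta\|^2+C.$$

The constant $C$ does not depend on $\eta$. We choose $\eta$ so that $C\eta^2\le\frac12$, and (6.3) follows. $\square$

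Taking $\ell$ constant and letting it tend to $0$, we get in particular

$$\int_{\Sigma\cap\{|z|\le1\}}\vartheta^2\,\bar h^q\,d\lambda\le C\,\omega(B(0,1))^q.\tag{6.11}$$

*Proof of Theorem 1.1.* We may assume that the family $B_i=B(x_i,r_i)$ is finite. Suppose first that $0\in\Gamma$, $B(0,K)\subset U$, $|x_i|\le\frac14$, and $r_i\le\frac14$. Take

$$\ell(y)=\min_i\big(r_i+\tfrac12|y-x_i|\big).$$

Since the balls are disjoint, $r_i/4\le\ell\le5r_i/4$ on $\frac12B_i$. The regions

$$\{(y,t)\in\Sigma:\ y\in\tfrac12B_i,\ r_i/8<t<r_i/4\}$$

are disjoint and have $\lambda$-measure comparable to $r_i^d$. On the $i$-th region, $\Lambda=1$, $\chi\approx1$, and $\bar h\approx\Theta(x_i,r_i)$. So (6.3) gives

$$\sum_i\Theta(x_i,r_i)^qr_i^d\le C\omega(B(0,1))^q.$$

In the general case, at most $C$ of the balls have radius $r_i>r/(4K)$. Each of them satisfies $\omega(B_i)\le\omega(2B)\le C\omega(B)$. We split the others into at most $C$ groups, each with centers in a ball of radius $r/(4K)$ centered on $\Gamma\cap B$. The previous estimate applies to each group after rescaling. This proves (1.3).

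For (1.4), cover $E$ by balls centered on $E$, with radii $r_i\le r$ and with $\sum r_i^d$ at most $C\mathcal H^d_\infty(E)$ plus an arbitrarily small number. Extract disjoint balls $B_i$ such that the $5B_i$ cover $E$. By doubling and Hölder's inequality,

$$\omega(E)\le C\sum_i\omega(B_i)\le C\Big(\sum_i\Theta(x_i,r_i)^qr_i^d\Big)^{1/q}\Big(\sum_ir_i^d\Big)^{1-1/q}.$$

Now (1.4) follows from (1.3). $\square$

## 7. Rectifiability and Dimension

We first record a weak type estimate. Let $B=B(x_0,r)$ be allowed. The Vitali covering lemma, doubling, and (1.3) give, for $N\geq1$,

$$\omega\Big(\Big\{x\in\Gamma\cap B:\ \sup_{s\le r}\Theta(x,s)>N\,\Theta(x_0,r)\Big\}\Big)\le CN^{1-q}\omega(B).\tag{7.1}$$

*Proof of Theorem 1.2.* We already know that $\omega\ll\mathcal H^d$. Let $E\subset\Gamma\cap U$ be a Borel set with $\mathcal H^d(E)>0$. By the density theorem [Mat, Theorem 6.2], there is $x\in E$ such that $\mathcal H^d(\Gamma\cap B(x,s)\setminus E)=o(s^d)$. For small $s$, (1.4) gives $\omega(B(x,s)\setminus E)<\omega(B(x,s))$. Hence $\omega(E)>0$.

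The same density theorem shows that $k(x)\le C\sup_{s\le r}\Theta(x,s)$ almost everywhere. We use (7.1) with $q+1$ in place of $q$ and integrate in $N$. This gives

$$\int_Bk^{q-1}d\omega\le C\big(\omega(B)/r^d\big)^{q-1}\omega(B),$$

which is (1.5). $\square$

From now on $q=2$. The next lemma converts information on the tilt into information on $\Gamma$. For $x\in\Gamma$, set

$$\mathcal B_R(x,s)=\{(y,t)\in\Sigma:\ |y-x|\le Rs,\ s/R\le t\le Rs\}.$$

**Lemma 7.1.** *For each $\beta_0>0$ there exist $R$ and $c>0$ such that $\beta(x,s)\geq\beta_0$ implies*

$$\int_{\mathcal B_R(x,s)}\vartheta^2\,d\mathrm{vol}\geq c.$$

*Proof.* Otherwise we can find $\varepsilon$-flat sets $\Gamma_k\ni0$ with $\beta(0,1)\geq\beta_0$, whose tilts tend to $0$ in $L^2_{loc}$. By (3.2), along a subsequence the fillings converge in $C^3_{loc}$ to a manifold $\Sigma_\infty$, and the sets converge locally to a set $\Gamma_\infty$.

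The tilt of $\Sigma_\infty$ vanishes, so $\Sigma_\infty$ is a union of vertical lines. Its slice at height $t$ lies within Hausdorff distance $C\varepsilon t$ of $\Gamma_\infty$. Letting $t\to0$, we get $\Sigma_\infty=\Gamma_\infty\times(0,\infty)$. Now (3.2), with $j=2$ and $r\to\infty$, shows that $\Gamma_\infty$ is a plane. This contradicts $\beta(0,1)\geq\beta_0$. $\square$

**Lemma 7.2.** *There is a $d$-rectifiable set $\Gamma_+$ such that $\lim_{s\to0}\Theta(x,s)=0$ for $\omega$-almost every $x\notin\Gamma_+$.*

*Proof.* The statement is local, so we work in a small ball $B$ where (6.11) applies after rescaling. By (7.1), $\limsup_{s\to0}\Theta(x,s)<\infty$ almost everywhere.

For $\sigma>0$, let $E_\sigma$ be the set of $x\in\Gamma\cap B$ such that

$$\liminf_{s\to0}\Theta(x,s)=0\quad\text{and}\quad\limsup_{s\to0}\Theta(x,s)>\sigma.$$

Given a large $N$, choose small disjoint balls $B(x_j,s_j)$ such that $\Theta(x_j,s_j)<\sigma/N$ and the balls $B(x_j,5s_j)$ cover $E_\sigma$. Apply (7.1) in each $B(x_j,5s_j)$, use doubling, and sum. We get $\omega(E_\sigma)\le CN^{-1}\omega(2B)$, and hence $\omega(E_\sigma)=0$.

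Therefore, at almost every point of $B$, either $\Theta(x,s)\to0$ or $x$ lies in one of the sets

$$G_j=\{x\in\Gamma\cap B:\ j^{-1}\le\Theta(x,s)\le j\ \text{ for all }s\le1/j\}.$$

On $G_j$ the measures $\omega$ and $\mathcal H^d$ are comparable [Mat, Theorem 6.9]. It remains to show that $G_j$ is rectifiable.

Fix $R$, and consider the cones $\mathcal C(x)=\{(y,t)\in\Sigma:|y-x|\le Rt,\ t\le t_0\}$, where $t_0$ is small in terms of $R$ and $j$. Let $z=(y,t)\in\mathcal C(x)$ for some $x\in G_j$. By (6.1) and doubling, $\bar h(z)\geq c_{R,j}$ and $\omega(B(y,2Rt))\le C_R\,t^d\,\bar h(z)$. So Fubini's theorem and (6.11) give

$$\int_{G_j}\int_{\mathcal C(x)}\vartheta^2\,d\mathrm{vol}\,d\omega(x)\le C_{R,j}\int\vartheta^2\,\bar h^2\,d\lambda<\infty,$$

where the last integral is taken over the union of the cones. This holds for every $R$. By Lemma 7.1, $\beta(x,s)\to0$ as $s\to0$ for almost every $x\in G_j$.

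Let $x$ be such a point, and assume also that it is a density point of $G_j$ for $\omega$. Fix $\theta>0$. For small $s$, the set $G_j\cap B(x,s)$ lies within $\theta s$ of $P(x,2s)$. Moreover, for $w\in P(x,2s)\cap B(x,s)$, the ball $B(w,\theta s)$ contains a ball of radius $\theta s/2$ centered on $\Gamma$. By doubling and density,

$$\mathcal H^d(G_j\cap B(w,\theta s))\geq c_{\theta,j}\,s^d.$$

These two properties say that $G_j$ is weakly linearly approximable. By the Marstrand–Mattila criterion [Mat, Theorem 16.2], a set of finite $\mathcal H^d$ measure with this property is rectifiable. $\square$

*Proof of Theorem 1.3.* Suppose that $E$ is purely unrectifiable. Then $\mathcal H^d(E\cap\Gamma_+)=0$, so $\omega(E\cap\Gamma_+)=0$ by Theorem 1.1. On the set where $\Theta(x,s)\to0$, the measure $\omega$ vanishes on all sets of $\sigma$-finite $\mathcal H^d$ measure [Mat, Theorem 6.9]. By Lemma 7.2, $\omega(E)=0$.

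Conversely, suppose that $\mathcal H^d(E\cap V)>0$ for some $C^1$ manifold $V$ of dimension $d$. By the Lebesgue density theorem on $V$ and Egorov's theorem, there exist a compact set $E'\subset E\cap V$ of positive measure and $s_0>0$ with the following properties, for $x\in E'$ and $s\le s_0$:

* $V$ coincides in $B(x,2s)$ with an $\varepsilon$-Lipschitz graph over its tangent plane at $x$;
* every point of $V\cap B(x,s)$ lies within $\varepsilon s$ of $E$.

Since $E\subset\Gamma$, the tangent plane at $x$ is $C\varepsilon$-close to $P(x,s)$. So every point of $\Gamma\cap B(x,s)$ lies within $C\varepsilon s$ of $V$.

Let $x_0$ be a density point of $E'$ in $V$, and let $B=B(x_0,r)$ with $r$ small. For $y\in\Gamma\cap B\setminus E'$, set $s(y)=\operatorname{dist}(y,E')$. Then $\operatorname{dist}(y,V)\le C\varepsilon s(y)$. Hence $B(y,s(y))$ contains a subset of $V\setminus E'$ of measure at least $c\,s(y)^d$. By the Vitali covering lemma,

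$$\mathcal H^d_\infty(\Gamma\cap B\setminus E')\le C\,\mathcal H^d(V\cap2B\setminus E')=o(r^d).$$

By (1.4), $\omega(B\setminus E')<\omega(B)$ for small $r$. Hence $\omega(E)>0$. $\square$

*Proof of Theorem 1.4.* Take a system of dyadic cubes on $\Gamma$, as in [HK]. The cubes of generation $j$ partition $\Gamma$. Each of them contains, and is contained in, a ball of $\Gamma$ of radius comparable to $\varrho^j$, where $\varrho\in(0,1)$ is fixed. For a cube $Q$ of generation $j$ and center $x_Q$, set $\mathfrak a(Q)=\omega(Q)^2\varrho^{-jd}$.

For small cubes, Lemma 7.1, (6.1), and doubling give

$$\mathfrak a(Q)\le C_{\beta_0}\int_{\mathcal B_R(x_Q,\varrho^j)}\vartheta^2\,\bar h^2\,d\lambda.$$

These regions have bounded overlap. So (6.11), after rescaling, yields

$$\sum_{Q'\subset Q}\mathfrak a(Q')\le C_{\beta_0}\,\mathfrak a(Q).$$

Fix a small cube $Q_0$, and let $\mathfrak a_j$ be the sum of $\mathfrak a(Q)$ over the subcubes of $Q_0$ of generation $j$. Then $\sum_{i\geq j}\mathfrak a_i\le C_{\beta_0}\mathfrak a_j$. Thus the tails of the series decay geometrically, and $\mathfrak a_j=O(\varrho^{2\theta j})$ for some $\theta=\theta(n,d,p,\beta_0)>0$.

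Let $Q_j(x)$ be the cube of generation $j$ that contains $x$. Then

$$\int_{Q_0}\sum_j\frac{\omega(Q_j(x))}{\varrho^{j(d+\theta)}}\,d\omega(x)=\sum_j\varrho^{-\theta j}\mathfrak a_j<\infty.$$

By doubling, $\omega(B(x,s))=o(s^{d+\theta})$ for $\omega$-almost every $x\in Q_0$. Therefore $\omega\ll\mathcal H^{d+\theta}$. $\square$
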